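\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\tot}[1]{\big\langle #1\big\rangle}

\title{An optimal bound for the size of the set $AAA+A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite non-empty set $A$ of non-zero complex numbers contains an element $y$ with $|A+y^2A|\gg|A|^2$. In particular,
$$|AAA+A|\gg |A|^2.$$
The same bound is proved for $AA/A+A$, $A/(AA)+A$ and $A/A+AA$. These estimates are optimal up to the constant. The corresponding statement for $AA+A$ is known to fail by a power of $|A|$.
\end{abstract}
\maketitle

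\section{Introduction}

For finite sets $A,B\subset\mathbb C^*=\mathbb C\setminus\{0\}$ and $\la\in\mathbb C^*$, write
$$A+B=\{a+b:a\in A,\ b\in B\},\qquad AB=\{ab:a\in A,\ b\in B\},$$
and define $A/B$, $A^{-1}$ and $\la A$ in the same way. The sum-product problem of Erd\H{o}s and Szemer\'edi asks how small $A+A$ and $AA$ can be at the same time. For real sets, Solymosi \cite{solymosi} showed that one of them has size at least $|A|^{4/3-o(1)}$, and this exponent has since been raised slightly. The expected exponent was $2$, until Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} constructed real counterexamples in number fields of large degree.

A set formed with both operations should be large for every $A$. The basic examples are $AA+A$ and $A/A+A$. Balog \cite{balog} conjectured that $|AA+A|\geq|A|^2$, and proved the following.

\begin{theorem}[Balog]\label{thm:balog}
Every finite set $A$ of positive reals satisfies
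$$|AA+A|\gg|A|^{3/2},\qquad |A/A+A|\gg|A|^{3/2}.$$
\end{theorem}

For $A/A+A$, the exponent was raised to $3/2+1/82$ by Shkredov \cite{shkredov} and to $3/2+1/26$ by Roche-Newton \cite{RN}. For $AA+A$, see \cite{RRSS} and \cite{SW}. The most recent exponents, due to Zhi \cite{zhi}, are $74/47$ for $A/A+A$ and $436/277$ for $AA+A$. Both are about $1.574$. Here we ignore logarithmic factors. Quadratic or nearly quadratic bounds are known for some sets involving several additions, such as $AA+AA+AA+AA$ \cite{balog}, $(A+A)/(A+A)$ \cite{BRN} and $A(A+A+A+A)$ \cite{MRS}.

Shakan \cite{shakan} observed that Balog's conjecture holds for sets of positive integers, because $|A+yA|=|A|^2$ when $y$ is the largest element of $A$. Over the reals the conjecture is false \cite{RRSS}. Roche-Newton, Schildkraut and Warren \cite{RSW} recently showed that even its exponent is wrong.

\begin{theorem}[Roche-Newton, Schildkraut and Warren]\label{thm:RSW}
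There are a constant $c>0$ and arbitrarily large finite sets $A\subset\mathbb R$ with $|AA+A|\leq|A|^{2-c}$.
\end{theorem}

It is natural to ask what survives of the conjecture. We show that, up to a constant factor, Shakan's observation holds for all sets once $y$ is replaced by $y^2$.

\begin{theorem}\label{thm:one}
Let $A\subset\mathbb C^*$ be finite and non-empty, and let $k$ be an integer with $|k|\geq2$. Then there are $y,y'\in A$ such that
$$|A+y^kA|\gg|A|^2,\qquad |A+(y')^kA^{-1}|\gg|A|^2.$$
The implied constant is absolute.
\end{theorem}

The first bound fails for every other integer $k$. For $k=0$ take an arithmetic progression. For $k=\pm1$ use Theorem \ref{thm:RSW}, noting that $|A+y^{-1}A|=|A+yA|\leq|AA+A|$.

Theorem \ref{thm:one} shows that one extra factor restores the order of magnitude conjectured by Balog, with no logarithmic loss.

\begin{cor}\label{cor:four}
For every finite $A\subset\mathbb C^*$, each of the sets
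$$AAA+A,\qquad \frac{AA}{A}+A,\qquad \frac{A}{AA}+A,\qquad \frac{1}{AAA}+A,\qquad \frac AA+AA$$
has size $\gg|A|^2$. So does the set $\{xy^2+z:x,y,z\in A\}$.
\end{cor}

Indeed, for every $y\in A$ the five sets contain, respectively,
$$A+y^2A,\quad A+y^2A^{-1},\quad A+y^{-2}A,\quad A+y^{-2}A^{-1},\quad y^{-1}(A+y^2A).$$
If $A$ is a geometric progression, then every set in the corollary has at most $4|A|^2$ elements. The bounds are therefore optimal up to the constant.

Most choices of $y$ work in Theorem \ref{thm:one}. Applying the theorem to the set of exceptions gives, for every $X>0$,
$$|\{y\in A:|A+y^kA|\leq X\}|\ll X^{1/2}.$$

Our main result is a version for two unrelated sets of arbitrary sizes.

\begin{theorem}\label{thm:main}
Let $A,B\subset\mathbb C^*$ be finite and non-empty, let $\gamma,\gamma'\in\mathbb C^*$, and let $k,l$ be integers with $|k|,|l|\geq2$. Put
$$\Lambda=\{\gamma a^k:a\in A\}\cup\{\gamma' b^l:b\in B\}.$$
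Then some $\la\in\Lambda$ satisfies
$$|A+\la B|\gg|A||B|,$$
with an absolute implied constant.
\end{theorem}

Theorem \ref{thm:one} follows by taking $\gamma=\gamma'=1$ and $(B,l)=(A,k)$ or $(A^{-1},-k)$.

We do not settle whether $|A/A+A|\geq|A|^{2-o(1)}$. By Theorem \ref{thm:RSW}, this cannot be proved by fixing the denominator. Fixing the numerator leads to the second bound of Theorem \ref{thm:one} with $k=1$, which our argument does not reach.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}

Take $B=A$ and $\la=y^2$. We may assume that $A$ lies in a number field. Two representations of the same element $t$ of $A+\la A$ give a non-zero number
$$D=a_1-a_2=\la(b_2-b_1).$$
Shakan's argument compares the two sides using one absolute value. We use all of them. At each place we keep the better of the two upper bounds for $D$, and then apply the product formula. Suppose that a typical $t$ has many representations. Averaging over pairs of representations shows that the height of $\la$ is at most the average height of a ratio $a_1/a_2$, up to a small error.

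On the other hand, $h(a_1/a_2)\leq h(a_1)+h(a_2)$ and $h(y^2)=2h(y)$. So if $A+y^2A$ is small for every $y\in A$, the triangle inequality is nearly an equality on average. This forces almost all of the height to come from rare events. At a typical place, most elements of $A$ have absolute value close to $1$, and a few are very large or very small. By the product formula, the large ones carry half of the total.

The large values give an additional saving. If $t$ is large at some place, then in most representations $t=a+\la b$ exactly one summand is large. The values of $a$ therefore form two clusters, one around $0$ and one around $t$. We detect this by writing their Vandermonde determinant in a basis of polynomials vanishing to high order at $0$ or at $t$. The saving is a fixed proportion of the height, and gives a contradiction. Sets of very small height are treated separately.

The idea of applying the product formula inside the fibres of a map, and then averaging over the fibres, comes from the proof of the weak pinned distance theorem \cite{openai}. Estimating an evaluation determinant in a basis adapted to clusters of points is the principle of the determinant method \cite{BP}. Neither paper's results are used below.

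\section{Notation and preliminary results}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ when $|X|\leq CY$ for an absolute constant $C$. We put $x^+=\max(x,0)$ and $\log0=-\infty$.

Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value on $\mathbb Q$, and give $v$ the weight $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For real numbers $f_v$, all but finitely many of them zero, write
$$\tot{f_v}=\sum_v w_vf_v.$$
Put $\eps_v=1$ if $v$ is archimedean and $\eps_v=0$ otherwise. Then $\tot{\eps_v}=1$ and
$$|x_1+\dots+x_n|_v\leq n^{\eps_v}\max_i|x_i|_v.$$
The product formula states that $\tot{\log|x|_v}=0$ for $x\in K^*$. The height of $x$ is
$$h(x)=\tot{(\log|x|_v)^+}=\tfrac12\tot{\,\big|\log|x|_v\big|\,}.$$
We have $h(1/x)=h(x)$, $h(xy)\leq h(x)+h(y)$ and $h(1\pm x)\leq h(x)+\log 2$. See \cite[Chapter 1]{BG} for these facts.

For a real random variable $\xi$ taking finitely many values, with independent copies $\xi_1,\xi_2$, define
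\begin{equation}\label{eq:M}
M(\xi)=\E\max(\xi_1,\xi_2)=\E\xi+\tfrac12\E|\xi_1-\xi_2|.
\end{equation}
Since $\E|\xi-\E\xi|\leq\E|\xi_1-\xi_2|$, we have
\begin{equation}\label{eq:dev}
\E|\xi-M(\xi)|\leq3\big(M(\xi)-\E\xi\big).
\end{equation}
The quantity $Q$ in the next lemma measures the loss in the triangle inequality.

\begin{lemma}\label{lem:prob}
Let $\sigma\in\mathbb R$, and put
$$\theta=\E(\xi-\sigma)^+,\qquad Q=\int_0^\infty\big(\Prob(\xi>\sigma+s)^2+\Prob(\xi<\sigma-s)^2\big)\,ds.$$
\begin{enumerate}
\item[(i)] $M(\xi)=\sigma+2\theta-Q$ and $\E|\xi-\sigma|=M(\xi)-\E\xi+Q$.
\item[(ii)] $\Prob(|\xi-\sigma|\leq8Q)\geq1/2$ and $\E(\xi-\sigma-1)^+\geq\theta-\sqrt Q$.
\item[(iii)] Let $t$ be another random variable taking finitely many values, and let $M(\xi\mid t)$ be the value of $M$ at the conditional law of $\xi$. Then $\E M(\xi\mid t)\leq M(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
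Let $P_+(s)$ and $P_-(s)$ be the two probabilities in the definition of $Q$. Then
$$M(\xi)-\sigma=\int_0^\infty\big(1-(1-P_+(s))^2\big)\,ds-\int_0^\infty P_-(s)^2\,ds=2\theta-Q.$$
Together with $\E|\xi-\sigma|=2\theta-(\E\xi-\sigma)$, this gives (i).

If $Q=0$ then $\xi=\sigma$ almost surely, and (ii) is clear. Otherwise, monotonicity gives $P_+(s)^2+P_-(s)^2\leq Q/s$, so $P_+(8Q)+P_-(8Q)\leq1/2$. Also, by the Cauchy--Schwarz inequality,
$$\theta-\E(\xi-\sigma-1)^+=\int_0^1P_+(s)\,ds\leq\sqrt Q.$$

For (iii), write $M(\xi)=\int_{\mathbb R}(\mathbf 1_{s>0}-\Prob(\xi\leq s)^2)\,ds$ and use
$$\E\big[\Prob(\xi\leq s\mid t)^2\big]\geq\Prob(\xi\leq s)^2.\qedhere$$
\end{proof}

We now give three bounds for the distances between the representations of a single sum. The third is the source of the additional saving.

\begin{lemma}\label{lem:det}
Let $z_1,\dots,z_n\in K^*$ be distinct, let $t\in K$, and suppose that $u_i=t-z_i$ is non-zero for each $i$. Fix a place $v$ and real numbers $\alpha,\beta$. Put
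\begin{align*}
\mathcal E_v&=\frac1{n^2}\Big(\sum_{i\neq j}\log|z_i-z_j|_v+\sum_i\log|z_i|_v\Big),\\
r_v&=|\alpha-\beta|+\frac1n\sum_i\Big(\big|\log|z_i|_v-\alpha\big|+\big|\log|u_i|_v-\beta\big|\Big)+\eps_v\log(2n),\\
p_i&=(\log|z_i|_v-\alpha)^++(\log|u_i|_v-\beta)^+,
\end{align*}
and $\mu=\max(\alpha,\beta,\log|t|_v)$. Then
\begin{align}
\mathcal E_v&\leq\frac1{n^2}\sum_{i,j}\log\max(|z_i|_v,|z_j|_v)+O(r_v/n),\label{eq:first}\\
\mathcal E_v&\leq\frac1{n^2}\sum_{i,j}\log\max(|u_i|_v,|u_j|_v)+O(r_v/n),\label{eq:second}\\
\mathcal E_v&\leq\frac{\alpha+\beta}2+\frac1n\sum_ip_i-\frac{\mu-\alpha}4+O(r_v/n).\label{eq:third}
\end{align}
\end{lemma}

\begin{proof}
Let $\Delta=\prod_{i<j}(z_j-z_i)=\det(z_i^{j-1})$. Each of the $n!$ terms of this determinant has absolute value at most $\prod_{i<j}\max(|z_i|_v,|z_j|_v)$. This proves \eqref{eq:first}. Since $z_i-z_j=u_j-u_i$, the same argument applies to the $u_i$. It gives \eqref{eq:second}, because the sums $\sum_i\log|z_i|_v$ and $\sum_i\log|u_i|_v$ differ by at most $nr_v$.

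For \eqref{eq:third}, put $m=\lfloor n/2\rfloor$ and $m'=n-m$. Write $u=t-z$, and consider three families of $n$ polynomials in $z$:
$$\{z^e\}\cup\{z^mu^f\},\qquad \{z^eu^{m'}\}\cup\{u^f\},\qquad \{z^eu^{m'}\}\cup\{z^mu^f\},$$
where $0\leq e<m$ and $0\leq f<m'$. All these polynomials have degree less than $n$.

Each of the first two families has one polynomial of every degree $0,\dots,n-1$, with leading coefficient $\pm1$. Its determinant of values at $z_1,\dots,z_n$ is therefore $\pm\Delta$. The coefficient matrix of the third family is block triangular. Modulo $z^m$, the polynomials $z^eu^{m'}$ form a triangular block with diagonal entries $t^{m'}$. The polynomials $z^mu^f$ form a triangular block on $z^m,\dots,z^{n-1}$ with diagonal entries $\pm1$. So the third determinant of values is $\pm t^{mm'}\Delta$.

For $0\leq e,f\leq m'$ we have
$$\log|z_i^eu_i^f|_v\leq e\alpha+f\beta+m'p_i.$$
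Put
$$P=\binom m2\alpha+\binom{m'}2\beta+m'\sum_ip_i+\eps_v\log n!.$$
Expanding the three determinants bounds $\log|\Delta|_v$ by
$$P+mm'\alpha,\qquad P+mm'\beta,\qquad P+mm'(\alpha+\beta-\log|t|_v),$$
respectively. The last bound is omitted if $t=0$. The smallest of these bounds is $P+mm'(\alpha+\beta-\mu)$, and so
$$2\log|\Delta|_v\leq(n-1)(m\alpha+m'\beta)-mm'(2\mu-\alpha-\beta)+2m'\sum_ip_i+2\eps_v\log n!.$$

Add $\sum_i\log|z_i|_v=n\alpha+O(nr_v)$ to both sides. The coefficients $(n-1)m+n$ and $(n-1)m'$ are both $n^2/2+O(n)$, and their sum is $n^2$. Hence
$$(n-1)(m\alpha+m'\beta)+n\alpha=\frac{n^2}2(\alpha+\beta)+O(nr_v).$$
For each $i$ we have $\log|t|_v\leq\max(\alpha,\beta)+p_i+\eps_v\log2$. Averaging over $i$ gives
$$0\leq\mu-\alpha\leq2\mu-\alpha-\beta\ll r_v.$$
Finally, $mm'=n^2/4+O(1)$ and $2m'\leq n+1$. Dividing by $n^2$ proves \eqref{eq:third}.
\end{proof}

The last preliminary result concerns points of small height on a line. Statements of this kind go back to Zhang \cite{zhang} and Zagier \cite{zagier}, and a sharper one is in \cite{BS}. We include a short proof.

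\begin{lemma}\label{lem:small}
There is an absolute constant $\eta>0$ with the following property. Let $z_i,u_i,t$ be as in Lemma \ref{lem:det}, with $t\neq0$. If $h(z_i/z_j)\leq\eta$ and $h(u_i/u_j)\leq\eta$ for all $i,j$, then $n\leq7$.
\end{lemma}

\begin{proof}
Suppose that $n\geq8$ and that $\eta$ is small. After dividing by $t$, we may assume that $t=1$. The identity
$$\frac{z_1}{u_1}=-\frac{u_2/u_1-1}{z_2/z_1-1}$$
gives $h(z_1/u_1)\leq2$. As $z_1+u_1=1$, it follows that $h(z_1),h(u_1)\leq3$. By Markov's inequality, archimedean places of total weight at least $1/2$ satisfy both
\begin{gather*}
\big|\log|z_1|_v\big|+\big|\log|u_1|_v\big|\leq48,\\
\frac1n\sum_i\Big(\big|\log|z_i/z_1|_v\big|+\big|\log|u_i/u_1|_v\big|\Big)\leq16\eta.
\end{gather*}
Fix such a place and regard the $z_i$ as complex numbers. For at least half of the indices $i$,
$$|z_i|^2=|z_1|^2+O(\eta),\qquad|1-z_i|^2=|1-z_1|^2+O(\eta).$$
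Subtracting gives $\operatorname{Re}z_i=\operatorname{Re}z_1+O(\eta)$, and then $(\operatorname{Im}z_i)^2=(\operatorname{Im}z_1)^2+O(\eta)$. Thus $z_i$ is within $O(\sqrt\eta)$ of $z_1$ or of $\overline{z_1}$. One of these two discs contains at least $n/4$ points. Hence at least $1/32$ of the ordered pairs $i\neq j$ satisfy $|(z_i-z_j)/z_1|_v\leq C\sqrt\eta$, where $C$ is absolute. We may assume that $C\sqrt\eta<1$.

For all other pairs and places, use
$$\log\Big|\frac{z_i-z_j}{z_1}\Big|_v\leq(\log|z_i/z_1|_v)^++(\log|z_j/z_1|_v)^++\eps_v\log2.$$
The product formula, averaged over $i\neq j$, now gives
$$0\leq2\eta+\log2+\tfrac1{64}\log(C\sqrt\eta).$$
This is false when $\eta$ is small enough.
\end{proof}

\section{Proof of the main theorem}

We first reduce to algebraic numbers. Consider the $\mathbb Q$-algebra generated by $\gamma$, $\gamma'$, the elements of $A\cup B$, their inverses, and the inverses of the non-zero differences of elements of $A\cup B$. By the Nullstellensatz it has a homomorphism $\phi$ to $\overline{\mathbb Q}$. This map is injective on $A$ and on $B$, and sends no generator to $0$. Also
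$$|A+\la B|\geq|\phi(A)+\phi(\la)\phi(B)|$$
for $\la\in\Lambda$. So we may assume that $A,B,\gamma,\gamma'$ lie in a number field $K$.

Suppose that, for some $0<\delta<1/2$,
\begin{equation}\label{eq:hyp}
|A+\la B|\leq\delta^2|A||B|\qquad\text{for all }\la\in\Lambda.
\end{equation}
We must show that $\delta\gg1$.

Let $a\in A$ and $b\in B$ be independent and uniformly distributed. Put
$$M_v=M(\log|a|_v),\qquad M_v'=M(\log|b|_v).$$
By \eqref{eq:M} and the product formula,
$$H_A:=\tot{M_v}=\frac1{|A|^2}\sum_{a_1,a_2\in A}h(a_1/a_2),$$
and likewise for $H_B:=\tot{M_v'}$. Let $H=H_A+H_B$.

\subsection{A lower bound for $H$}

Suppose that $H<\eta/4$, with $\eta$ as in Lemma \ref{lem:small}. Choose $a_0\in A$ with $\E h(a/a_0)<\eta/4$. At least half of the elements of $A$ satisfy $h(a/a_0)\leq\eta/2$. They form a set $A_0$ in which every ratio has height at most $\eta$. Define $B_0\subset B$ in the same way.

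By Lemma \ref{lem:small}, each non-zero element of $A_0+\la B_0$ has at most seven representations. Zero has at most $\min(|A_0|,|B_0|)$ representations. It follows that $|A_0+\la B_0|\gg|A||B|$, and so $\delta\gg1$. From now on we may assume that
\begin{equation}\label{eq:Hlow}
H\geq\eta/4\gg1.
\end{equation}

\subsection{An upper bound for individual heights}

For $\la\in\Lambda$, put
$$L_v(\la)=\log|\la|_v+M_v'-M_v,\qquad C_v(\la)=\tfrac12\big(\log|\la|_v+M_v'+M_v\big).$$
Then
\begin{equation}\label{eq:min}
\min\big(M_v,\log|\la|_v+M_v'\big)=C_v(\la)-\tfrac12|L_v(\la)|,\qquad\tot{C_v(\la)}=\tfrac12H.
\end{equation}
Define
$$\sigma_v=\frac{M_v-M_v'-\log|\gamma|_v}{k},\qquad\sigma_v'=\frac{M_v-M_v'-\log|\gamma'|_v}{l}.$$
These numbers are chosen so that
\begin{equation}\label{eq:L}
L_v(\gamma a^k)=k(\log|a|_v-\sigma_v),\qquad L_v(\gamma'b^l)=l(\log|b|_v-\sigma_v').
\end{equation}

We claim that
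\begin{equation}\label{eq:crude}
\tot{|L_v(\la)|}\ll H\qquad\text{for all }\la\in\Lambda.
\end{equation}
By \eqref{eq:dev} and Markov's inequality, at least half of the elements of $A$, and at least half of those of $B$, satisfy respectively
$$\tot{\,\big|\log|a|_v-M_v\big|\,}\leq6H_A,\qquad\tot{\,\big|\log|b|_v-M_v'\big|\,}\leq6H_B.$$
Since $\delta<1/2$, two distinct pairs of such elements give the same sum in $A+\la B$. Thus
$$D=a_1-a_2=\la(b_2-b_1)\neq0.$$
At each place, use the better of these two expressions for $D$. By \eqref{eq:min},
$$\log|D|_v\leq C_v(\la)-\tfrac12|L_v(\la)|+\sum_{i=1}^2\Big(\big|\log|a_i|_v-M_v\big|+\big|\log|b_i|_v-M_v'\big|\Big)+\eps_v\log2.$$
The product formula gives $\tot{|L_v(\la)|}\leq25H+2\log2$. With \eqref{eq:Hlow}, this proves \eqref{eq:crude}.

By \eqref{eq:L} and \eqref{eq:crude}, \emph{every} $a\in A$ and \emph{every} $b\in B$ satisfy
\begin{equation}\label{eq:each}
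\tot{\,\big|\log|a|_v-\sigma_v\big|\,}\ll H,\qquad\tot{\,\big|\log|b|_v-\sigma_v'\big|\,}\ll H.
\end{equation}
Since $|M_v-\sigma_v|\leq2\E\big|\log|a|_v-\sigma_v\big|$, we get $\tot{|M_v-\sigma_v|}\ll H$, and similarly $\tot{|M_v'-\sigma_v'|}\ll H$. Combining these with \eqref{eq:crude} gives
\begin{equation}\label{eq:radii}
\tot{\,\big|\log|\la|_v+\sigma_v'-\sigma_v\big|\,}\ll H\qquad\text{for all }\la\in\Lambda.
\end{equation}

\subsection{Averaging over the sums}

Let $\theta_v,Q_v$ be the quantities of Lemma \ref{lem:prob} for $\xi=\log|a|_v$ and $\sigma=\sigma_v$. Let $\theta_v',Q_v'$ be those for $\xi=\log|b|_v$ and $\sigma=\sigma_v'$. None of them depends on $\la$.

Fix $\la\in\Lambda$, and consider the random variable $t=a+\la b$. Let $n=n(t)$ be the number of its representations, and list them as
$$t=z_i+u_i,\qquad z_i\in A,\quad u_i\in\la B,\quad 1\leq i\leq n.$$
Given $t$, the pair $(a,\la b)$ is uniform on this list. We apply Lemma \ref{lem:det} at every place, with
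$$\alpha=\sigma_v,\qquad\beta=\log|\la|_v+\sigma_v'.$$
The quantities $\mathcal E_v$ and $r_v$ are now functions of $t$. The product formula gives
\begin{equation}\label{eq:zero}
\tot{\E\,\mathcal E_v}=0.
\end{equation}

We first bound the error terms. By \eqref{eq:Hlow}, \eqref{eq:each} and \eqref{eq:radii}, for every $t$ we have $\tot{r_v}\ll H+\log(2n)\ll H\sqrt n$. By the Cauchy--Schwarz inequality and \eqref{eq:hyp},
$$\E\,n^{-1/2}=\frac1{|A||B|}\sum_{t\in A+\la B}n(t)^{1/2}\leq\left(\frac{|A+\la B|}{|A||B|}\right)^{1/2}\leq\delta.$$
Writing $e_v=\E(r_v/n)$, we conclude that
\begin{equation}\label{eq:error}
\tot{e_v}\ll\delta H.
\end{equation}

The main term of \eqref{eq:first} is $M(\log|a|_v\mid t)$. That of \eqref{eq:second} is $\log|\la|_v+M(\log|b|_v\mid t)$. Take expectations, and apply Lemma \ref{lem:prob}(iii) and \eqref{eq:min}. The better of the two bounds is
\begin{equation}\label{eq:simple}
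\E\,\mathcal E_v\leq C_v(\la)-\tfrac12|L_v(\la)|+O(e_v).
\end{equation}

\subsection{The saving from two clusters}

Taking expectations in \eqref{eq:third} gives
$$\E\,\mathcal E_v\leq\frac{\alpha+\beta}2+\theta_v+\theta_v'-\frac14\E(\mu-\alpha)+O(e_v),$$
where $\mu=\max(\alpha,\beta,\log|t|_v)$. By Lemma \ref{lem:prob}(i),
$$\frac{\alpha+\beta}2+\theta_v+\theta_v'=C_v(\la)+\frac{Q_v+Q_v'}2.$$

It remains to bound $\E(\mu-\alpha)$ from below. By Lemma \ref{lem:prob}(ii), the event $\log|b|_v\leq\sigma_v'+8Q_v'$ has probability at least $1/2$. On this event, the identity $a=t-\la b$ gives
$$\log|a|_v\leq\max\big(\log|t|_v,\beta+8Q_v'\big)+\eps_v\log2\leq\mu+8Q_v'+\eps_v.$$
The event is independent of $a$, and $\mu\geq\alpha$ always. Using Lemma \ref{lem:prob}(ii) again,
$$\E(\mu-\alpha)\geq\tfrac12\E\big(\log|a|_v-\sigma_v-8Q_v'-\eps_v\big)^+\geq\tfrac12\big(\theta_v-8Q_v'-\eps_v\sqrt{Q_v}\big).$$
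Put
$$G_v=\tfrac14\theta_v-3(Q_v+Q_v')-\eps_v\sqrt{Q_v}.$$
The estimates of this subsection show that
\begin{equation}\label{eq:cluster}
\E\,\mathcal E_v\leq C_v(\la)-\tfrac12G_v+O(e_v).
\end{equation}

At each place, take the better of \eqref{eq:simple} and \eqref{eq:cluster}. Sum over the places, using \eqref{eq:min}, \eqref{eq:zero} and \eqref{eq:error}. We obtain
\begin{equation}\label{eq:key}
\tot{\max\big(|L_v(\la)|,G_v\big)}\leq H+\rho\qquad\text{for all }\la\in\Lambda,
\end{equation}
where $\rho=C\delta H$ and $C$ is an absolute constant.

\subsection{Averaging over $\la$}

We first ignore $G_v$. By \eqref{eq:L}, Lemma \ref{lem:prob}(i) and the product formula,
\begin{equation}\label{eq:meanL}
\E\tot{|L_v(\gamma a^k)|}=|k|\big(H_A+\tot{Q_v}\big),
\end{equation}
and the analogous identity holds for $B$. We now use the assumption $|k|,|l|\geq2$. Averaging \eqref{eq:key} over each of the two parts of $\Lambda$ gives
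$$2H_A+|k|\tot{Q_v}\leq H+\rho,\qquad2H_B+|l|\tot{Q_v'}\leq H+\rho.$$
Since $H=H_A+H_B$, it follows that
\begin{equation}\label{eq:tight}
|H_A-H_B|\leq\rho,\qquad|k|\tot{Q_v}+|l|\tot{Q_v'}\leq2\rho.
\end{equation}
In particular, $2H_A\geq H-\rho$ and $\tot{Q_v+Q_v'}\leq\rho$.

Now we use $G_v$. By \eqref{eq:L} and Lemma \ref{lem:prob}(ii), at each place we have $|L_v(\gamma a^k)|\leq8|k|Q_v$ with probability at least $1/2$. Since $\max(x,y)=x+(y-x)^+$,
$$\E\max\big(|L_v(\gamma a^k)|,G_v\big)\geq\E|L_v(\gamma a^k)|+\tfrac12\big(G_v-8|k|Q_v\big).$$
Sum this over the places. By \eqref{eq:key}, \eqref{eq:meanL} and \eqref{eq:tight},
$$H+\rho\geq H-\rho+\tfrac12\tot{G_v}-8\rho,$$
so $\tot{G_v}\leq20\rho$. The archimedean places have total weight $1$, and hence
$$\tot{\eps_v\sqrt{Q_v}}\leq\tot{Q_v}^{1/2}\leq\sqrt\rho.$$
The definition of $G_v$ therefore gives
\begin{equation}\label{eq:upper}
\tot{\theta_v}\leq92\rho+4\sqrt\rho.
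\end{equation}

On the other hand, $\tot{\sigma_v}=(H_A-H_B)/k$ has absolute value at most $\rho/2$. By Lemma \ref{lem:prob}(i),
\begin{equation}\label{eq:lower}
2\tot{\theta_v}=H_A-\tot{\sigma_v}+\tot{Q_v}\geq\tfrac12H-\rho.
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower}, we find that
$$H\ll\rho+\sqrt\rho\ll\delta H+\sqrt{\delta H}.$$
By \eqref{eq:Hlow}, this forces $\delta\gg1$. Theorem \ref{thm:main} follows. \qed

\begin{thebibliography}{99}

\bibitem{balog} A. Balog, `A note on sum-product estimates', \textit{Publ. Math. Debrecen} \textbf{79} (2011), 283--289.

\bibitem{BRN} A. Balog and O. Roche-Newton, `New sum-product estimates for real and complex numbers', \textit{Discrete Comput. Geom.} \textbf{53} (2015), 825--846.

\bibitem{BS} F. Beukers and H. P. Schlickewei, `The equation $x+y=1$ in finitely generated groups', \textit{Acta Arith.} \textbf{78} (1996), 189--199.

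\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, `The sum-product conjecture is false for real numbers', \textit{arXiv:2605.28781} (2026).

\bibitem{BG} E. Bombieri and W. Gubler, `Heights in Diophantine geometry', \textit{Cambridge University Press} (2006).

\bibitem{BP} E. Bombieri and J. Pila, `The number of integral points on arcs and ovals', \textit{Duke Math. J.} \textbf{59} (1989), 337--357.

\bibitem{MRS} B. Murphy, O. Roche-Newton and I. D. Shkredov, `Variations on the sum-product problem', \textit{SIAM J. Discrete Math.} \textbf{29} (2015), 514--540.

\bibitem{openai} OpenAI, `The weak pinned planar distance theorem', preprint, github.com/openai/math (2026).

\bibitem{RN} O. Roche-Newton, `An improved bound for the size of the set $A/A+A$', \textit{arXiv:1810.10846} (2018).

\bibitem{RRSS} O. Roche-Newton, I. Z. Ruzsa, C.-Y. Shen and I. D. Shkredov, `On the size of the set $AA+A$', \textit{J. Lond. Math. Soc.} \textbf{99} (2019), 477--494.

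\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, `More sum-product type counterexamples: products with shifts and $AA+A$', \textit{arXiv:2606.24583} (2026).

\bibitem{shakan} G. Shakan, `Sum and product estimate over integers, rationals, and reals', \textit{MathOverflow}, question 168844.

\bibitem{shkredov} I. D. Shkredov, `On a question of A. Balog', \textit{Pacific J. Math.} \textbf{280} (2016), 227--240.

\bibitem{solymosi} J. Solymosi, `Bounding multiplicative energy by the sumset', \textit{Adv. Math.} \textbf{222} (2009), 402--408.

\bibitem{SW} S. Stevens and A. Warren, `On sum sets and convex functions', \textit{Electron. J. Combin.} \textbf{29} (2022), Paper No. 2.18.

\bibitem{zagier} D. Zagier, `Algebraic numbers close to both 0 and 1', \textit{Math. Comp.} \textbf{61} (1993), 485--491.

\bibitem{zhang} S. Zhang, `Positive line bundles on arithmetic surfaces', \textit{Ann. of Math.} \textbf{136} (1992), 569--587.

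\bibitem{zhi} Y. Zhi, `Expansion estimates via double-popular-sum methods and weighted collisions', \textit{arXiv:2612.25515} (2026).

\end{thebibliography}
\end{document}
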